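\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bM}{\mathbb{M}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\Ho}{\mathrm{Ho}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Cat}{\mathrm{Cat}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\orb}{/\!\!/}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}

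\begin{document}

\title[Rigidity of homotopy categories]{Rigidity of the homotopy categories of $n$-types and weak $n$-categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Definitions of weak $n$-groupoid and of weak $n$-category are traditionally compared through their homotopy categories. We show that nothing is lost in doing so. If the homotopy category of a cocomplete $\infty$-category is equivalent, merely as a category, to that of $n$-types, of spaces, of weak $n$-categories or of $(\infty,n)$-categories, then this equivalence lifts to an equivalence of $\infty$-categories. The proof uses wreath products to recover mapping spaces and homotopy pushouts from the homotopy category.
\end{abstract}

\maketitle

\section{Introduction}\label{int}

A basic problem in higher category theory is to decide when two definitions describe the same objects. The traditional test is to invert the equivalences on both sides and compare the resulting categories. Loday's theorem on cat$^n$-groups \cite{lod} and Tamsamani's theorem on weak $n$-groupoids \cite{tam} are statements of this kind, as are Simpson's conjectures on weak units \cite{sim1}. So is the conclusion of \cite{pao}, where Paoli shows that semistrict Tamsamani groupoids suffice to describe the homotopy category of connected $n$-types. Baez and Dolan went further and proposed the test as a general criterion: two definitions of weak $n$-category should count as the same if their homotopy categories are equivalent \cite[\S5]{bd}.

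This criterion has since been abandoned as too weak. A homotopy category has forgotten the mapping spaces and the homotopy colimits, and there are different homotopy theories with equivalent homotopy categories; see the introduction of \cite{sch}. Some of the questions left open in \cite[\S10]{pao} already concern information which the homotopy category does not display. Today one asks for an equivalence of $\infty$-categories, and the unicity theorems of To\"en \cite{toe} and of Barwick and Schommer-Pries \cite{bsp} characterize the theory of $(\infty,n)$-categories by axioms on an $\infty$-category.

In this paper we prove that the criterion of Baez and Dolan is nevertheless correct, provided that homotopy colimits exist. Let $\Cat_{(m,n)}$ be the $\infty$-category of weak $(m,n)$-categories, where $0\leq n\leq m\leq\infty$ and $n$ is finite. For $n=0$ its objects are the $m$-types (all spaces if $m=\infty$), for $m=n$ they are the weak $n$-categories, and for $m=\infty$ they are the $(\infty,n)$-categories. Our main result, Theorem \ref{main}, says the following.

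\medskip
\noindent\emph{If $\cC$ is a cocomplete $\infty$-category, then every equivalence of ordinary categories $\Ho(\cC)\simeq\Ho(\Cat_{(m,n)})$ is induced by an equivalence $\cC\simeq\Cat_{(m,n)}$.}
\medskip

The given equivalence need not come from a functor on $\cC$, and it is not assumed to respect any structure. In particular, a model category with the homotopy category of spaces is a model for the homotopy theory of spaces, and likewise for $n$-types and for higher categories (Corollary \ref{modelcat}). The theorem also determines the self-equivalences of these homotopy categories (Corollary \ref{aut}). For spaces and for $m$-types there is only the identity, and in general there are only the $2^n$ dualities. Thus a given model of weak $n$-groupoids can satisfy the homotopy hypothesis in at most one way.

The closest earlier result is Schwede's theorem that the stable homotopy category is rigid \cite{sch}. There the competing theory is assumed to be stable and the equivalence to be triangulated, so that suspensions and cofibre sequences are preserved from the start. Here the main difficulty is that we are given nothing of the kind. Other known results need more than the homotopy category: either a functor preserving finite limits or colimits \cite[\S7.6]{cis}, or the homotopy categories of all diagram categories \cite{ren}. We know of no earlier rigidity theorem for the bare homotopy category of spaces or of higher categories.

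Our method has two parts. The first recovers mapping spaces and certain pushouts. It rests on a property of wreath products: maps into $X\wr Q$ are maps out of a covering space, and in any model the monodromy of $X\wr Q$ can only permute the factors. The second part shows that objects with discrete or aspherical mapping spaces determine all the others, already within the homotopy category. For spaces this uses the Kan--Thurston theorem \cite{kt}, in the spirit of Baumslag, Dyer and Heller \cite{bdh}. For higher categories it follows the idea, due to Barwick and Kan \cite{bk}, that every higher category is a localization of a strict one.

\section{Organization of the paper and overview of the method}\label{orga}

Write $\cD=\Cat_{(m,n)}$ and $\cH=\Ho(\cD)$, and suppose that $\cC$ is cocomplete with homotopy category $\cH$. Then $\cC$ and $\cD$ have the same objects and the same homotopy classes of maps, but a priori they have different mapping spaces and different colimits. A pushout in either of them is only a weak pushout in $\cH$, and weak pushouts are far from unique. We must exclude the possibility that the colimits of $\cC$ are larger or smaller than the usual ones.

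Section \ref{back} collects the background. The argument then has four steps.
\begin{itemize}
\item[a)] We compute the mapping spaces of $\cC$ into a wreath product (Lemmas \ref{mono} and \ref{natural}). We deduce that the copower $K\otimes A$ in $\cC$ is the product $K\times A$ when $K$ is a $1$-type, and then that $\cC$ and $\cD$ have the same mapping spaces up to homotopy (Theorem \ref{maps}). This settles the case $n=0$.
\item[b)] Using a), we show that a pushout in $\cD$ whose vertex is $0$-truncated is also a pushout in $\cC$ (Theorem \ref{push}).
\item[c)] For $n\geq 1$ we consider the strict $n$-categories which can be built from Joyal's category $\Theta_n$ by coproducts and such pushouts. We show that they are dense in $\cH$ (Theorem \ref{dense}). This step does not involve $\cC$.
\item[d)] By a) and b) there is a nerve functor $\cC\to\cD$. By b) and c) it induces the given equivalence of homotopy categories. Being a right adjoint, it is then an equivalence (Theorem \ref{main}).
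\end{itemize}
These steps occupy Sections \ref{secmap} to \ref{secmain}. Section \ref{furth} lists some questions which remain open.

\section{Background}\label{back}

All $\infty$-categories are assumed locally small, and $\cS$ is the $\infty$-category of spaces. Limits and colimits are meant in the sense of \cite{lur}, unless they are said to be taken in a homotopy category. We write $[A,X]$ for the set of homotopy classes of maps. The following form of the Mayer--Vietoris sequence will be used throughout.

\begin{remark}\label{mv}
A zig-zag $B_0\leftarrow A_1\to B_1\leftarrow\cdots\to B_k$ in the homotopy category of a cocomplete $\infty$-category lifts to that $\infty$-category, uniquely up to equivalence. Let $P$ be its colimit. A map $P\to X$ consists of maps $B_i\to X$ together with gluing homotopies on the $A_i$. Hence $P$ is a weak colimit in the homotopy category. If two maps $P\to X$ are homotopic on each $B_i$, then up to homotopy one is obtained from the other by changing the gluing homotopies by loops in the spaces $\Map(A_i,X)$. In particular they are homotopic if these spaces are discrete.
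\end{remark}

\subsection{Weak $(m,n)$-categories}\label{weak}

We use Rezk's definition \cite{rez}. For its comparison with other definitions, including those in the style of Tamsamani and Simpson, see \cite{bsp}, \cite{hau}, \cite{sim2}.

Let $\cP(\Theta_n)$ be the $\infty$-category of presheaves of spaces on $\Theta_n$. Denote by $c_k$ the $k$-cell, by $\partial c_k$ its boundary, and by $\Sigma$ the categorical suspension, so that $\Sigma U$ has two objects and hom-object $U$. Then $\cD=\Cat_{(m,n)}$ is the full subcategory of presheaves $X$ satisfying three conditions.
\begin{itemize}
\item[(i)] $X$ is local for the spine inclusions. These express each object of $\Theta_n$ as a globular sum, that is, as an iterated pushout of cells.
\item[(ii)] $X$ is local for the maps $U_k\to c_k$, $0\leq k<n$. Here $U_k$ is the pushout of
\[
\Sigma^k\Delta^3\longleftarrow\Sigma^k(\Delta^1\amalg\Delta^1)\longrightarrow\Sigma^k(\Delta^0\amalg\Delta^0),
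\]
in which the edges $02$ and $13$ are collapsed.
\item[(iii)] If $m<\infty$, the map $X(c_n)\to X(\partial c_n)$ has $(m-n)$-truncated fibres. Equivalently, $X$ is local for $\Sigma^nS^{m-n+1}\to c_n$.
\end{itemize}
The $\infty$-category $\cD$ is presentable and cartesian closed \cite{rez}. We denote its terminal object by $*$. For $n\geq1$ an object $X$ has a space of objects and hom-objects $X(x,y)$, which are $(m-1,n-1)$-categories.

An object is \emph{gaunt} if it is $0$-truncated. The gaunt objects form an ordinary category $\cG$ containing $\Theta_n$. They are the strict $n$-categories whose only invertible cells are identities \cite{bsp}. For $n\geq 1$, an object is gaunt if and only if its space of objects is discrete and its hom-objects are gaunt.

An object $Z$ is \emph{connected} if its classifying space $|Z|$ is connected, that is, if it has exactly two maps to $\mathbf{2}=*\amalg *$. Every object is a coproduct of connected ones, and a connected object receives a map from $*$.

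\subsection{Covering spaces and wreath products}\label{cover}

Assume that $m\geq1$. Then every $1$-type $K$ is an object of $\cD$, and
\[
\Map_\cD(K\times A,X)\simeq\Map(K,\Map_\cD(A,X)).
\]
For a group $Q$ we have $\Map_\cD(Z,BQ)\simeq\Map(|Z|,BQ)$.

Taking fibres identifies the objects $E\to BQ$ of $\cD$ over $BQ$ with the objects $F$ of $\cD$ endowed with an action of $Q$. Indeed this holds in $\cP(\Theta_n)$. The maps in (i)--(iii) have simply connected classifying spaces at both ends, so $E$ is local if and only if $F$ is. We write $E=F\orb Q$, and we call the self-maps of $F$ given by elements of $Q$ \emph{translations}. For a $Q$-set $Y$ we let $Q$ act on $X^Y$ by permuting the factors. The \emph{wreath product} is $X\wr Q=X^Q\orb Q$.

\begin{lemma}\label{cov}
Let $E\to BQ$ have fibre $F$, and let $\rho:T\to BQ$ have fibre $\wt T$.
\begin{itemize}
\item[a)] Let $Z$ be connected. An element of $[Z,E]$ lifts to $[Z,F]$ if and only if its image in $[Z,BQ]$ is constant. Two lifts differ by a translation.
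\item[b)] Maps $T\to X\wr Q$ over $BQ$ correspond to maps $\wt T\to X$. If two of them are homotopic as maps $T\to X\wr Q$, then the corresponding maps $\wt T\to X$ differ by an automorphism of $\wt T$ over $T$.
\item[c)] A map over $BQ$ is an equivalence if it is so on fibres.
\end{itemize}
\end{lemma}

\begin{proof}
Part a) is the exact sequence of the fibration $\Map_\cD(Z,E)\to\Map_\cD(Z,BQ)$. The fundamental group of its base at the constant map is $Q$. For b), the functor $X\mapsto X\wr Q$ is right adjoint to taking the fibre. A homotopy between maps into $X\wr Q$ projects to a loop at $\rho$, and this loop acts on $\wt T$ over $T$. Part c) is clear.
\end{proof}

\subsection{Dense subcategories of homotopy categories}\label{secdense}

A full subcategory $\cK$ of an ordinary category is \emph{dense} if every natural transformation $[-,X]|_\cK\to[-,Y]|_\cK$ is induced by a unique map $X\to Y$. Call $p:M\to X$ a \emph{presentation} of $X$ if $M\in\cK$ and $p$ is the joint coequalizer of a family of pairs $W\rightrightarrows M$ with $W\in\cK$.

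\begin{lemma}\label{crit}
Let $\cK$ be closed under finite coproducts. Suppose that for every $z:Z\to X$ with $Z\in\cK$ there are a presentation $p$ of $X$ and an epimorphism $Z'\to Z$, with $Z'\in\cK$, such that $Z'\to X$ factors through $p$. Then $\cK$ is dense.
\end{lemma}

\begin{proof}
Let $\alpha:[-,X]|_\cK\to[-,Y]|_\cK$ be natural. Presentations of $X$ exist, as we see by taking $Z$ initial. For each presentation $p$, naturality gives $\alpha(p)=f_p\,p$ for a unique $f_p:X\to Y$. If $z$ and $p$ are related as in the statement, then $\alpha(z)=f_pz$, since this holds after composing with the epimorphism.

Given two presentations $p:M\to X$ and $p':M'\to X$, apply the hypothesis to $M\amalg M'\to X$. We obtain a presentation $p''$ with $\alpha(p)=f_{p''}p$ and $\alpha(p')=f_{p''}p'$. Hence $f_p=f_{p''}=f_{p'}$, and this map is the unique one inducing $\alpha$.
\end{proof}

\begin{proposition}\label{kt}
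The $1$-types are dense in $\Ho(\cS)$.
\end{proposition}

\begin{proof}
By the Kan--Thurston theorem \cite{kt}, every space $X$ receives an acyclic map $p:M\to X$ from a $1$-type. For any acyclic map $p$, the function $[X,Y]\to[M,Y]$ is injective, and its image consists of the maps which kill the kernel of $\pi_1p$ on each component \cite[\S3]{hh}. So $p$ is a presentation. The relevant pairs $S^1\rightrightarrows M$ consist of a loop in this kernel and the constant loop in the same component.

Given $Z\to X$, choose an acyclic map from a $1$-type $Z'$ to the homotopy pullback $Z\times_XM$. Then $Z'\to Z$ is acyclic, hence an epimorphism in $\Ho(\cS)$, and Lemma \ref{crit} applies.
\end{proof}

\section{The mapping spaces of a model}\label{secmap}

The goal of this section is Theorem \ref{maps}, which says that the mapping spaces are determined, up to natural homotopy equivalence, by the category $\cH=\Ho(\cD)$.

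\subsection{Models and their first properties}

\begin{definition}
A \emph{model} of $\cH$ is a cocomplete $\infty$-category $\cC$ together with an equivalence $\Ho(\cC)\simeq\cH$.
\end{definition}

We fix a model and identify $\Ho(\cC)$ with $\cH$. We speak of $\cC$-pushouts and of $\cD$-pushouts. Fibres, pullbacks and quotients $F\orb Q$ of objects are always formed in $\cD$. For a space $K$ we write $K\otimes A$ for the copower \emph{in} $\cC$. Thus
\begin{equation}\label{adj}
[K\otimes A,X]\cong[K,\Map_\cC(A,X)],
\end{equation}
naturally on homotopy categories. The map $K\to *$ induces $\pr:K\otimes A\to A$.

\begin{lemma}\label{first}
\begin{itemize}
\item[a)] Products and coproducts in $\cD$ are also products and coproducts in $\cC$.
\item[b)] The spaces $\Map_\cC(Z,\mathbf{2})$ are discrete. If $K$ and $A$ are connected, so is $K\otimes A$.
\item[c)] If $m\geq1$, then $\pi_1\Map_\cC(*,BS_3)\neq1$, where $S_3$ is the symmetric group.
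\end{itemize}
\end{lemma}

\begin{proof}
a) Coproducts in $\cC$ and in $\cD$ are both coproducts in $\cH$, so they agree. A product in $\cD$ is a product in $\cH$. By \eqref{adj} the map
\[
\textstyle\Map_\cC(A,\prod X_i)\to\prod\Map_\cC(A,X_i)
\]
therefore induces a bijection on $[K,-]$ for all $K$, and so it is an equivalence.

b) The object $\mathbf{2}$ is a Boolean ring in $\cH$, so by a) the space $\Map_\cC(Z,\mathbf{2})$ is a Boolean ring in $\Ho(\cS)$. On the component of $0$ the multiplication is null on both axes, so it is zero on homotopy groups. Its composite with the diagonal is the identity, so this component is contractible. The other components are its additive translates. The second claim now follows from \eqref{adj}.

c) Let $W$ be the $\cC$-pushout of $B\bZ/3\leftarrow *\to B\bZ/3$. It is connected by b) and Remark \ref{mv}. There are maps $u,v:W\to B\bZ/3$ which restrict on the two copies to $(\id,\id)$ and to $(\id,-\id)$. Their composites with $B\bZ/3\to BS_3$ agree on both copies. If $\pi_1\Map_\cC(*,BS_3)$ were trivial, these composites would be equal by Remark \ref{mv}. The homomorphisms $\pi_1|W|\to\bZ/3$ induced by $u$ and $v$ would then be conjugate in $S_3$, so that $v=\pm u$. This is false.
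\end{proof}

\begin{remark}\label{sets}
Suppose that $m=n=0$, so that $\cH$ is the category of sets. Every non-empty set is a retract of a power of $\mathbf{2}$. By a) and b) all mapping spaces of $\cC$ are discrete, and so $\cC\simeq\cH$. From now on we assume that $m\geq1$.
\end{remark}

\subsection{The monodromy of a wreath product}

We cannot yet compute any loop in a mapping space of $\cC$. What we can say is that such a loop acts on the fibre of a wreath product by a permutation. This gives a homomorphism from an unknown fundamental group onto a known one.

Fix a connected object $A$ and put $\Gamma=\Map_\cC(A,-)$. Let $Q$ be a group, $Y$ a $Q$-set and $u:A\to X$ a map. Let $\Psi$ be the component of $u$ in $\Gamma X$, and put $\Lambda=\pi_1\Psi$. By Lemma \ref{first} a), the component of the diagonal of $u$ in $\Gamma(X^Y)$ is $\Phi=\Psi^Y$. The maps $X^Y\to X^Y\orb Q\to BQ$ induce maps of components
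\[
\Phi\overset{j}{\longrightarrow}\bE\longrightarrow\bB .
\]
Here $\bB$ is the component of the constant map in $\Gamma(BQ)$, so it depends only on $A$ and $Q$.

\begin{lemma}\label{mono}
\begin{itemize}
\item[(i)] The map $j$ exhibits $\Phi$ as the homotopy fibre of $\bE\to\bB$, and it is injective on homotopy groups.
\item[(ii)] The monodromy of each $g\in\pi_1\bB$ is homotopic to a translation of $\Phi$.
\item[(iii)] Suppose that $\Lambda\neq1$ and that $Y$ is faithful. Then distinct translations of $\Phi$ are not homotopic, and (ii) defines a surjective homomorphism $\theta:\pi_1\bB\to Q$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $K$ be a connected space. We apply Lemma \ref{cov} a) to the connected object $K\otimes A$. Since translations fix the diagonal of $u$, we obtain:
\begin{itemize}
\item[$(*)$] a map $K\to\bE$ which is null in $\bB$ lifts to $\Phi$, and two lifts differ by a translation.
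\end{itemize}

(i) The diagonal of $u$ is invariant, so it gives a map $A\times BQ\to X^Y\orb Q$ over $BQ$. As $\Gamma$ preserves products, this yields a homotopy section of $\bE\to\bB$. Hence the homotopy fibre $\Phi'$ is connected, and $\pi_k\Phi'$ is the kernel of $\pi_k\bE\to\pi_k\bB$.

The composite $\Phi\to\bB$ is null, so $j$ factors through $\Phi'$. By $(*)$, a sphere in $\Phi$ which is null in $\bE$ is a translate of a null map, so $j$ is injective on homotopy groups. By $(*)$ again, $\Phi'\to\bE$ factors through $j$ up to free homotopy. So the image of $\pi_k\Phi$ contains a $\pi_1\bE$-conjugate of $\pi_k\Phi'$. The latter subgroup is invariant, and therefore $\Phi\to\Phi'$ is an equivalence.

(ii) The monodromy and the identity are both lifts of $j$, so $(*)$ applies.

(iii) A translation permutes the factors $\Lambda_y$ of $\pi_1\Phi=\Lambda^Y$, whereas inner automorphisms preserve each factor. This gives the first claim. Thus $\theta$ is defined, and conjugation by an element of $\pi_1\bE$ lying over $g$ carries $\Lambda_y$ to $\Lambda_{\theta(g)y}$.

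For $q\in Q$ the maps $jq$ and $j$ are freely homotopic. So $q$ acts on $\pi_1\Phi\subset\pi_1\bE$ as conjugation by some element of $\pi_1\bE$, and $q$ is in the image of $\theta$.
\end{proof}

Up to conjugation $\theta$ does not depend on base points, so we regard it as a map $\bB\to BQ$ in $\Ho(\cS)$. The hypotheses of (iii) hold for $X=BS_3$, $u$ constant and $Y=Q$. This follows from Lemma \ref{first} c), because $*$ is a retract of $A$.

\begin{lemma}\label{natural}
The map $\theta:\bB\to BQ$ is independent of the choice of $(X,u,Y)$ satisfying (iii). It is natural in $Q$ and in $A$.
\end{lemma}

\begin{proof}
Consider two sets of data $(A,Q,X,u,Y)$ and $(A_1,Q_1,X_1,u_1,Y_1)$ satisfying (iii). Suppose given
\begin{itemize}
\item[--] maps $A_1\to A$ and $X\to X_1$ which carry $u$ to $u_1$ and induce a non-trivial homomorphism $\Lambda\to\Lambda_1$;
\item[--] a homomorphism $\phi:Q\to Q_1$ and a $Q$-equivariant inclusion $Y_1\subset Y$.
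\end{itemize}
These induce $X^Y\orb Q\to X_1^{Y_1}\orb Q_1$ over $B\phi$. For a suitable choice of base path, the resulting homomorphism $\pi_1\bE\to\pi_1\bE_1$ maps $\Lambda_y$ non-trivially into $(\Lambda_1)_y$ for each $y\in Y_1$. Let $g\in\pi_1\bB$ have image $g_1\in\pi_1\bB_1$. Conjugating by a lift of $g$, we find $\theta_1(g_1)y=\phi(\theta g)y$ for all $y\in Y_1$. Hence $\theta_1(g_1)=\phi(\theta g)$.

For independence, compare two choices with $(X\times X',(u,u'),Y\amalg Y')$. For naturality in $Q$, take $X=X_1=BS_3$, $Y=Q\amalg Q_1$ and $Y_1=Q_1$. For naturality in $A$, take $X=X_1=BS_3$ and $Y=Y_1=Q$. In the last two cases $u$ is constant, and $\Lambda\to\Lambda_1$ is non-trivial since it is the identity on the common retract $\pi_1\Map_\cC(*,BS_3)$.
\end{proof}

\subsection{Copowers by aspherical spaces}

The idea of the next proposition is that the universal cover of $BQ$ is a point. Correspondingly, the $Q$-fold cover of $BQ\otimes A$ should be $A$. We test this by mapping into a wreath product.

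\begin{proposition}\label{copow}
Let $K=BQ$. Suppose that $s:K\to\Map_\cC(*,BQ)$ satisfies $\theta s=\id$ in $\Ho(\cS)$, and let $\rho:K\otimes *\to K$ be its adjoint. Then for every object $A$ the map
\[
K\otimes A\longrightarrow(K\otimes *)\times A\overset{\rho\times\id}{\longrightarrow}K\times A
\]
is an isomorphism in $\cH$.
\end{proposition}

\begin{proof}
Both sides preserve coproducts, so we may assume that $A$ is connected. Put $T=K\otimes A$. The composite $T\to K\otimes *\to BQ$ is adjoint to a map $s_A:K\to\bB$, and $\theta s_A=\id$ by Lemma \ref{natural}. Let $\wt T$ be the fibre of $T\to BQ$. The base point of $K$ gives a map $A\to T$, which lifts to $u:A\to\wt T$. Let $\pi$ be the composite $\wt T\to T\to A$, so that $\pi u=\id$. By Lemma \ref{cov} c) it is enough to prove that $u\pi=\id$.

\smallskip
\emph{Step 1: translations fix $u\in[A,\wt T]$.} Let $F_0=(BS_3)^Q$ and $E_0=F_0\orb Q$. Let $\Phi_0\to\bE_0\to\bB$ be the fibration of Lemma \ref{mono} for the constant map $A\to BS_3$. Let $\bM\to K$ be its pullback along $s_A$, with fibre inclusion $\iota:\Phi_0\to\bM$. Every translation $q$ of $\Phi_0$ is a monodromy of $\bM$, so $\iota q=\iota$ in $\Ho(\cS)$.

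The projections of $\bM$ give maps $\bM\otimes A\to T$ and $\bM\otimes A\to E_0$, which agree in $[\bM\otimes A,BQ]$. So they lift to a map
\[
w:\bM\otimes A\longrightarrow T\times_{BQ}E_0=(\wt T\times F_0)\orb Q .
\]
The restriction of $w$ to the connected object $\Phi_0\otimes A$ lifts to a map
\[
(v,c):\Phi_0\otimes A\longrightarrow\wt T\times F_0 .
\]
By Lemma \ref{cov} a), after translating we may assume that $c$ is adjoint to the inclusion $\Phi_0\subset\Gamma F_0$. The same lemma gives $v=u_1\circ\pr$ for some translate $u_1$ of $u$.

Precomposing with $q\otimes A$ turns $(v,c)$ into $(v,qc)$. Since $\iota q=\iota$, this is another lift of the same map. Hence $(v,qc)=(q_0v,q_0c)$ for some $q_0\in Q$. By Lemma \ref{mono} (iii) we have $q_0=q$, so $qv=v$. As $\pr$ has a section, $qu_1=u_1$. This holds for all $q$, so $u=u_1$ is fixed by $Q$.

\smallskip
\emph{Step 2: $u\pi=\id$.} Let $X=\wt T\times BS_3$ and $u'=(u,\mathrm{const}):A\to X$. The triple $(X,u',Q)$ satisfies the hypotheses of Lemma \ref{mono} (iii). Let $\Psi^Q\to\bE\to\bB$ be the corresponding fibration, and let $\bM'\to K$ be its pullback along $s_A$.

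After re-identifying the fibre by a translation, each $q\in\pi_1K$ acts on it as the translation $q$. Projection to one factor $\Psi^Q\to\Psi$ is adjoint to a map $\bM'\to\Psi\wr Q$ over $K$. On fibres this map permutes the coordinates, so it is an equivalence. The space of sections of $\bM'\to K$ is therefore $\Psi$, which is connected. Consequently any two maps $K\to\bE$ which lift $s_A$ up to homotopy are homotopic.

Now consider the maps $(\id,\mathrm{const})$ and $(u\pi,\mathrm{const})$ from $\wt T$ to $X$. By Lemma \ref{cov} b) they give two maps $T\to X\wr Q$ over $BQ$. By Step 1, both restrict on $A$ to the diagonal of $u'$. So their adjoints are maps $K\to\bE$ lifting $s_A$, and they are homotopic. By Lemma \ref{cov} b) we get $\id=u\pi\sigma$ for some automorphism $\sigma$ of $\wt T$ over $T$. Since $\pi\sigma=\pi$, we conclude that $u\pi=\id$.
\end{proof}

\begin{theorem}\label{maps}
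There are isomorphisms $K\otimes A\cong K\times A$ in $\cH$, natural in the $1$-type $K$ and in $A\in\cH$, and compatible with the projections to $A$. They are induced by isomorphisms
\[
\Map_\cC(A,X)\cong\Map_\cD(A,X)
\]
in $\Ho(\cS)$, natural in $A,X\in\cH$.
\end{theorem}

\begin{proof}
For $Q=\bZ$ a map $s$ as in Proposition \ref{copow} exists, because $\theta$ is surjective on $\pi_1$. Hence $S^1\otimes A\cong S^1\times A$, naturally in $A$ and compatibly with the maps from and to $A$. This gives a bijection between the conjugacy classes of $\pi_1(\Map_\cC(A,X),f)$ and those of $\pi_1(\Map_\cD(A,X),f)$. The bijection is natural in $A$ and $X$, and it preserves the trivial class.

We claim that $\theta:\Map_\cC(*,BQ)\to BQ$ is an equivalence for every $Q$. Its source is connected, and it is surjective on $\pi_1$. A loop $g$ in the source is a map $S^1\otimes *\to BQ$. It therefore has the form $B\phi\circ\rho$ for some $\phi:\bZ\to Q$, which means that $g$ is the image of the loop $s$ under $B\phi$. By Lemma \ref{natural}, $\theta(g)$ is conjugate to $\phi(1)$. If $\theta(g)=1$, then $\phi$ is trivial and so is $g$. Thus $\theta$ is bijective on $\pi_1$.

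For any $Z$ and $f:Z\to BQ$, the group $\pi_2(\Map_\cC(Z,BQ),f)$ is the kernel of
\[
\pi_1(\Map_\cC(S^1\otimes Z,BQ),f\circ\pr)\longrightarrow\pi_1(\Map_\cC(Z,BQ),f).
\]
Whether a homomorphism is injective can be read off from its effect on conjugacy classes. The corresponding homomorphism for $\cD$ is injective, since $BQ$ is $1$-truncated in $\cD$. Hence $\pi_2\Map_\cC(Z,BQ)=0$ for all $Z$ and all base points. Taking $Z=S^{k-2}\otimes *$, we find that $\pi_k\Map_\cC(*,BQ)=0$ for all $k\geq2$. This proves the claim.

We can now take $s=\theta^{-1}$ in Proposition \ref{copow}, and this choice is natural in $Q$. The first assertion follows for connected $K$, and for all $1$-types by taking coproducts. It yields natural bijections
\[
[K,\Map_\cC(A,X)]\cong[K\otimes A,X]\cong[K\times A,X]\cong[K,\Map_\cD(A,X)].
\]
The second assertion follows by Proposition \ref{kt}.
\end{proof}

\section{Pushouts with gaunt vertex}\label{secpush}

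Theorem \ref{maps} holds only up to homotopy, so it does not compare the gluing homotopies which make up a pushout. In this section we compare them when the $\cD$-pushout is gaunt.

The idea is to mark the two ends of a gluing homotopy by freely adjoining many automorphisms at each end. The relative position of the two sets of markers is a map out of $(K\vee K)\times A_0$, where $K$ is a wedge of circles. So it can be seen in $\cH$. It determines the gluing homotopy up to loops which commute with the markers. The first lemma shows that such loops disappear when the markers are erased.

\subsection{Freely adjoined automorphisms}

Consider maps $a_i:A_0\to A_i$ and $f_i:A_i\to X$, for $i=1,2$. Choose a regular cardinal $\kappa$ such that $A_0$ is $\kappa$-compact in $\cD$, and let $K$ be a wedge of $\kappa$ circles. Let $\wh X$ be the $\cD$-colimit of
\[
K\times A_1\longleftarrow A_1\overset{f_1}{\longrightarrow}X\overset{f_2}{\longleftarrow}A_2\longrightarrow K\times A_2 .
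\]
Let $k_i:K\times A_i\to\wh X$ be the structure maps, and let $r:\wh X\to X$ be the retraction which collapses $K$. The map $k_i\circ(K\times a_i)$ is adjoint to a map $K\to\Map_\cD(A_0,\wh X)$. By Theorem \ref{maps} it is also adjoint to a map $K\to\Map_\cC(A_0,\wh X)$.

\begin{lemma}\label{central}
Suppose that some $e:X\to X$ factors through a gaunt object and satisfies $ef_i=f_i$ in $\cH$ for $i=1,2$. Fix $i$. Then every element of $\pi_1\Map_\cC(A_0,\wh X)$ which commutes with the image of $\pi_1K$ is sent to $1$ by $r$.
\end{lemma}

\begin{proof}
The isomorphism of Theorem \ref{maps} is compatible with $r$ and with the maps from $K$, and the statement is insensitive to base paths. So it is enough to prove it for $\Map_\cD$.

Let $z$ be such an element. The object $\wh X$ is the $\kappa$-filtered colimit of the objects $\wh X_0$ constructed in the same way from the sub-wedges $K_0\subset K$ with fewer than $\kappa$ circles. Hence $z$ comes from some $\wh X_0$. Choose a circle $\lambda$ which is not in $K_0$.

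We define a map $\psi:\wh X\to X\wr\bZ/2$. On $\wh X_0$ it is the composite
\[
\wh X_0\xrightarrow{\ (r,\,er)\ }X\times X\longrightarrow X\wr\bZ/2 .
\]
To extend it to $\wh X$ we must choose, for each remaining circle, a loop of maps out of $A_1$ and a loop of maps out of $A_2$. On $A_i$ the map $(r,er)$ is homotopic to the diagonal $(f_i,f_i)$. So there is a loop which exchanges the two factors, and we choose it for $\lambda$. All the other loops are chosen constant.

Put $G=\pi_1(\Map_\cD(A_0,X),f_ia_i)$. Then $G\times G$ is a subgroup of the fundamental group of $\Map_\cD(A_0,X\wr\bZ/2)$, and conjugation by $\psi(\lambda)$ exchanges its factors. We have $\psi(z)=(r(z),1)$, because $e$ factors through a gaunt object. As $z$ commutes with $\lambda$, we get $(r(z),1)=(1,r(z))$. Hence $r(z)=1$.
\end{proof}

\subsection{Comparison of pushouts}

\begin{theorem}\label{push}
Let $A_1\leftarrow A_0\to A_2$ be a diagram in $\cH$, with $\cD$-pushout $P$ and $\cC$-pushout $P'$. If $P$ is gaunt, there is a unique map $P'\to P$ in $\cH$ compatible with the maps from $A_1$ and $A_2$, and it is an isomorphism.
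\end{theorem}

\begin{proof}
By Theorem \ref{maps}, a gaunt object is $0$-truncated in $\cC$ as well as in $\cD$. By Remark \ref{mv} there is a unique $t:P'\to P$ under $A_1$ and $A_2$. There is also some $s:P\to P'$ under $A_1$ and $A_2$, and $ts=\id$. Put $e=st$.

It is enough to show that the identity of $P'$ factors through $P$. For then $P'$ is gaunt, and $e=\id$ by Remark \ref{mv}.

Apply the construction preceding Lemma \ref{central} to $X=P'$ and its structure maps $f_i:A_i\to P'$. The map $e$ satisfies the hypothesis of that lemma. Consider the zig-zag
\begin{equation}\label{zig}
K\times A_1\leftarrow K\times A_0\to(K\vee K)\times A_0\leftarrow K\times A_0\to K\times A_2 ,
\end{equation}
in which the two middle maps are given by the two inclusions of $K$. Its $\cD$-colimit is
\[
\wh P=(K\times A_1)\amalg_{A_0}(K\times A_2).
\]
By Theorem \ref{maps}, the zig-zag \eqref{zig} is isomorphic in $\cH$ to the one with $\otimes$ in place of $\times$. So its $\cC$-colimit is
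\[
\wh P'=(K\otimes A_1)\amalg_{A_0}(K\otimes A_2)=(K\otimes A_1)\amalg_{A_1}P'\amalg_{A_2}(K\otimes A_2).
\]
The inclusion $P'\to\wh P'$ is induced by the map of zig-zags given by the base point of $K$.

By the last description there is a map $c:\wh P'\to\wh X$ which restricts to $k_i$ on $K\otimes A_i$ and to the inclusion on $P'$. Both $\wh P$ and $\wh P'$ are weak colimits of \eqref{zig} in $\cH$. So there are maps
\[
\wh P'\overset{b}{\longrightarrow}\wh P\overset{c'}{\longrightarrow}\wh X
\]
such that $b$ is compatible with the two cocones, and $c'$ induces the same cocone as $c$. Then $c'b$ and $c$ agree on all the objects of \eqref{zig}. By Remark \ref{mv}, $c'b$ is obtained from $c$ by changing the two gluing homotopies by loops
\[
z_i\in\pi_1\bigl(\Map_\cC(K\otimes A_0,\wh X),\;k_i\circ(K\otimes a_i)\bigr),\qquad i=1,2 .
\]

Now restrict to $P'$. The maps $c'b|_{P'}$ and $c|_{P'}$ differ by the restrictions $\bar z_i$ of the $z_i$ to the base point of $K$. Since $z_i$ is a map $S^1\times K\to\Map_\cC(A_0,\wh X)$, the loop $\bar z_i$ commutes with the image of $\pi_1K$. By Lemma \ref{central}, $r(\bar z_i)=1$. Therefore
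\[
rc'b|_{P'}=rc|_{P'}=\id_{P'} .
\]

Finally, $rc':\wh P\to P'$ restricts on $K\times A_i$ to $rk_i$, which factors through the projection to $A_i$. The $\cD$-pushout of $\wh P$ along these two projections is $P$. So $rc'$ factors through $P$, and hence so does $\id_{P'}$.
\end{proof}

\section{A dense class of gaunt $n$-categories}\label{seccell}

In this section $n\geq1$, and the model $\cC$ plays no role. We show that the objects to which Theorem \ref{push} gives access are dense in $\cH$. The idea is to write an object as a colimit over a poset and to replace this colimit by the lax colimit. The lax colimit is gaunt, and the original object is recovered from it by inverting arrows, which is a coequalizer in $\cH$.

\subsection{Cellular objects}

\begin{definition}
The class $\cK$ of \emph{cellular} objects is the smallest class of gaunt objects which contains $\Theta_n$, is closed under coproducts, and contains every $\cD$-pushout of its members that is gaunt.
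\end{definition}

\begin{lemma}\label{cyl1}
If $Z$ is cellular, so is $[1]\times Z$.
\end{lemma}

\begin{proof}
The functor $[1]\times-$ preserves colimits and gaunt objects. Every object of $\Theta_n$ is obtained from cells by iterated pushouts whose vertices are in $\Theta_n$. So it is enough to treat $Z=c_k$. The case $k=0$ is clear. For $k\geq1$, the presheaf $[1]\times c_k$ is the union of the two representables $[2](c_{k-1},*)$ and $[2](*,c_{k-1})$, which correspond to the two ways around the square. They meet in the diagonal copy of $c_k$.
\end{proof}

In the next two subsections colimits are computed in $\Cat_{(\infty,n)}$. Those we need turn out to be gaunt, so they are also colimits in $\cD$. We use the fact that the two functors which send an object over $[1]$ to its fibres preserve colimits. This is a case of \cite[Axiom C.3]{bsp}; the right adjoints adjoin a strict terminal or initial object.

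\subsection{Mapping cylinders}

\begin{lemma}\label{cyl2}
Let $f:A\to B$ be a map of gaunt objects, and let
\[
M=([1]\times A)\amalg_{\{1\}\times A}B .
\]
Then the fibres of $M\to[1]$ are $A$ and $B$, and $M$ is gaunt.
\end{lemma}

\begin{proof}
The first claim holds because taking fibres preserves colimits. The fibres are full subcategories, and there are no arrows from $B$ to $A$. It remains to show that $M(a,b)$ is gaunt for $a\in A$ and $b\in B$.

Let $r:M\to B$ be the evident retraction. The map $\max:[1]\times[1]\to[1]$ and the projection $[1]\times B\to B$ induce a natural transformation $\eta:[1]\times M\to M$ from the identity to $r$. Both $\eta|_B$ and $r\eta$ are identity transformations. Consider the maps
\[
r:M(a,b)\to B(fa,b),\qquad\eta_a^*:B(fa,b)\to M(a,b).
\]
We have $r\circ\eta_a^*\simeq(r\eta_a)^*\simeq\id$, and by naturality $\eta_a^*\circ r\simeq(\eta_b)_*\simeq\id$. So $M(a,b)\simeq B(fa,b)$.
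\end{proof}

\subsection{Lax colimits over posets}

Let $I$ be a poset in which every set $\{i\mid i\leq j\}$ is finite, and let $Y:I\to\cK$ be a diagram. For a downward closed subset $J\subset I$ let $W_J(i)$ be the poset $\{j\in J\mid i\leq j\}$, and form the coend
\[
M_J=\int^{i\in I}W_J(i)\times Y_i .
\]
It depends only on the restriction of $Y$ to $J$, and it maps to $J$. We write $M_{\leq j}$ and $M_{<j}$ when $J$ is the set of elements $\leq j$ or $<j$.

\begin{proposition}\label{lax}
The object $M_I$ is cellular.
\end{proposition}

\begin{proof}
The coend preserves colimits in the weight $W$, and it commutes with $[1]\times-$. We make three observations.

a) If $J'\subset J$ are downward closed, then $M_{J'}$ is the full subcategory of $M_J$ on the objects lying over $J'$. Indeed $J'$ is the fibre over $0$ of a map $J\to[1]$, and taking this fibre preserves colimits.

b) For $i\leq j$, the poset $W_{\leq j}(i)$ is the cone on $W_{<j}(i)$. Hence $W_{\leq j}$ is the mapping cylinder of the map from $W_{<j}$ to the representable weight $I(-,j)$. The coend of this representable weight is $Y_j$. So $M_{\leq j}$ is the mapping cylinder of a map $M_{<j}\to Y_j$.

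c) The height of $j$ is the greatest length of a chain ending at $j$. Let $I_h$ be the set of elements of height at most $h$, and put $I_{-1}=\emptyset$. A chain in $I_h$ contains at most one element of height $h$. So the nerve of $W_{I_h}(i)$ is obtained from that of $W_{I_{h-1}}(i)$ by attaching the nerves of the $W_{\leq j}(i)$ along those of the $W_{<j}(i)$, where $j$ runs over the elements of height $h$. Hence $M_{I_h}$ is the pushout of
\[
M_{I_{h-1}}\longleftarrow\coprod_jM_{<j}\longrightarrow\coprod_jM_{\leq j}.
\]
Similarly $M_I$ is the colimit of the sequence $M_{I_h}$.

By a), the object $M_J$ is gaunt as soon as $M_{\leq j}$ is gaunt for all $j\in J$. This is because every object over $j$, and every non-empty hom-object with target over $j$, belongs to $M_{\leq j}$. By b), Lemma \ref{cyl2} and induction on the height, all the $M_J$ are therefore gaunt.

We next show by induction on $h$ that $M_J$ is cellular for every $I$, $Y$ and $J\subset I_h$. We may assume that $J=I_h$. For $j$ of height $h$ the object $M_{<j}$ is cellular by induction, so $M_{\leq j}$ is cellular by b) and Lemma \ref{cyl1}. Then $M_{I_h}$ is cellular by c).

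Finally, the colimit of a sequence is the pushout of the coproduct of its even terms and the coproduct of its odd terms along the coproduct of all its terms. So $M_I$ is cellular.
\end{proof}

\subsection{Density}

\begin{theorem}\label{dense}
The cellular objects are dense in $\cH$.
\end{theorem}

\begin{proof}
We verify the hypothesis of Lemma \ref{crit}. Let $z:Z\to X$ with $Z$ cellular, and let $\cK_0$ be the full subcategory of $\cD$ on $\Theta_n$ and $Z$. Since $\Theta_n$ is dense in the $\infty$-category $\cD$, so is $\cK_0$. Thus $X$ is the colimit of the canonical diagram $(\cK_0)_{/X}\to\cD$.

There is a cofinal map from a poset $I$ to $(\cK_0)_{/X}$ \cite[\S4.2.3]{lur}. The map which sends a non-empty finite chain in $I$ to its maximum is cofinal. After replacing $I$ by its poset of chains, we may therefore assume that each element has finitely many predecessors. We obtain a diagram $Y:I\to\cK$ whose colimit in $\cD$ is $X$. By cofinality, $z$ factors through some $Y_i\to X$.

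The maps $W_I(i)\to *$ induce $p:M_I\to X$. Each $Y_i\to X$ factors through $p$, and hence so does $z$. By Proposition \ref{lax} it remains to show that $p$ is a presentation.

Let $T\in\cD$. The poset $W_I(i)$ has least element $i$. By cartesian closure, the map
\[
\Map_\cD(Y_i,T)\longrightarrow\Map_\cD(W_I(i)\times Y_i,T)
\]
is the inclusion of a union of components. These consist of the functors $W_I(i)\to T^{Y_i}$ which invert the arrows $i\leq j$. Passing to ends, we see that $\Map_\cD(X,T)\to\Map_\cD(M_I,T)$ is also the inclusion of a union of components. A map $M_I\to T$ lies in it if and only if, for all $i\leq j$, its composite with the map
\[
l_{ij}:[1]\times Y_i\to W_I(i)\times Y_i\to M_I
\]
factors through the projection to $Y_i$. This says that it coequalizes, in $\cH$, the map $l_{ij}$ and the composite of $l_{ij}$ with the retraction of $[1]\times Y_i$ onto $\{0\}\times Y_i$. The objects $[1]\times Y_i$ are cellular, so $p$ is a presentation.
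\end{proof}

\section{The rigidity theorem}\label{secmain}

\subsection{The nerve of a model}

Let $n\geq1$ and let $\cC$ be a model of $\cH$. By Theorem \ref{maps}, the gaunt objects span a full subcategory of $\cC$ with discrete mapping spaces. It is therefore the ordinary category $\cG$. In particular $\Theta_n$ is a full subcategory of $\cC$, and we have an adjunction
\[
L:\cP(\Theta_n)\rightleftarrows\cC:N,\qquad NX(\vartheta)=\Map_\cC(\vartheta,X).
\]
For gaunt $Z$, the presheaf $NZ$ is $Z$ itself.

\begin{proposition}\label{nerve}
The functor $N$ takes values in $\cD$. The counit $LZ\to Z$ is an equivalence for every cellular $Z$.
\end{proposition}

\begin{proof}
Let $R:\cP(\Theta_n)\to\cD$ be the reflection. If $RU$ is gaunt, the map $U\to RU=NRU$ has an adjoint $LU\to RU$. Call $U$ \emph{tame} if $RU$ is gaunt and this map is an equivalence.

Representables are tame, and so are coproducts of tame presheaves. Let $U$ be a pushout of tame presheaves such that $RU$ is gaunt. Then $LU$ and $RU$ are the $\cC$-pushout and the $\cD$-pushout of the same diagram in $\cH$. So $U$ is tame by Theorem \ref{push}.

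It follows that spines are tame, since the partial globular sums have their reflections in $\Theta_n$. By induction on $k$, the presheaves
\[
\Sigma^k(\Delta^0\amalg\Delta^0)=\partial c_{k+1}=c_k\amalg_{\partial c_k}c_k,\qquad
\Sigma^k(\Delta^1\amalg\Delta^1)=c_{k+1}\amalg_{\partial c_k}c_{k+1}
\]
are tame for $0\leq k<n$. Hence so is $U_k$, whose reflection is $c_k$. Thus $L$ inverts the maps in conditions (i) and (ii) of Section \ref{weak}, and $NX$ satisfies these conditions.

Since $\partial c_n$ is tame, the map $NX(c_n)\to NX(\partial c_n)$ is the restriction map
\[
\Map_\cC(c_n,X)\to\Map_\cC(\partial c_n,X).
\]
By Theorem \ref{maps} it is isomorphic in $\Ho(\cS)$ to the corresponding map for $\cD$. So $NX$ satisfies (iii), and $NX\in\cD$.

Consequently $L$ inverts the maps $U\to RU$. Hence a gaunt coproduct or $\cD$-pushout of tame objects of $\cD$ is tame, and all cellular objects are tame.
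\end{proof}

\subsection{The main result}

\begin{theorem}\label{main}
Let $0\leq n\leq m\leq\infty$ with $n$ finite, and let $\cC$ be a cocomplete $\infty$-category. Every equivalence of categories $\Ho(\cC)\simeq\Ho(\Cat_{(m,n)})$ is naturally isomorphic to the functor induced by an equivalence of $\infty$-categories $\cC\simeq\Cat_{(m,n)}$.
\end{theorem}

\begin{proof}
The case $m=0$ is Remark \ref{sets}, so let $m\geq1$. We identify $\Ho(\cC)$ with $\cH$ as before.

If $n=0$, put $N=\Map_\cC(*,-)$. By Theorem \ref{maps} it takes values in $\cD$, and $NX\cong X$ naturally in $X\in\cH$. It has the left adjoint $K\mapsto K\otimes *$.

If $n\geq1$, let $N:\cC\to\cD$ be the nerve, whose left adjoint is the restriction of $L$. Proposition \ref{nerve} gives bijections
\[
[Z,NX]\cong[LZ,X]\cong[Z,X],
\]
natural in the cellular object $Z$ and in $X\in\cH$. By Theorem \ref{dense}, $NX\cong X$ naturally in $X$.

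In both cases $N$ is a right adjoint which induces the given equivalence of homotopy categories. The unit and counit of the adjunction are then invertible in the homotopy categories. So they are equivalences, and $N$ is an equivalence.
\end{proof}

\begin{remark}
Some hypothesis on $\cC$ is necessary when $m\geq1$, as is shown by the ordinary category $\cH$ itself. It is enough to assume that $\cC$ has finite limits and finite colimits. Indeed, the argument dual to Lemma \ref{first} a), applied to cotensors by spheres, then shows that the coproducts of $\cH$ are coproducts in $\cC$.
\end{remark}

\subsection{Consequences}

The localization of a model category is cocomplete \cite[Chapter 7]{cis}. Two combinatorial model categories with equivalent localizations are connected by a zig-zag of Quillen equivalences \cite{dug}, \cite[\S A.3.7]{lur}. We therefore have the following result.

\begin{corollary}\label{modelcat}
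Let $\mathcal{M}$ be a model category whose homotopy category is equivalent to that of spaces, of $m$-types, of weak $n$-categories or of $(\infty,n)$-categories. Then $\mathcal{M}$ presents the corresponding $\infty$-category. If $\mathcal{M}$ is combinatorial, it is Quillen equivalent to Rezk's model category for that theory.
\end{corollary}

Reversing the cells in a chosen set of dimensions gives $2^n$ automorphisms of $\Theta_n$, and hence of $\cD$. We call them the \emph{dualities}.

\begin{corollary}\label{aut}
Every self-equivalence of $\Ho(\Cat_{(m,n)})$ is isomorphic to exactly one duality. In particular, every self-equivalence of the homotopy category of spaces, or of $m$-types, is isomorphic to the identity.
\end{corollary}

\begin{proof}
By Theorem \ref{main}, a self-equivalence $F$ of $\cH$ lifts to $\cD$. If $n=0$, the lift preserves colimits and the point, so it is equivalent to the identity.

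Let $n\geq1$. The lift preserves $0$-truncated objects, so $F$ restricts to a self-equivalence of $\cG$. By \cite[\S4]{bsp}, this restriction is isomorphic to exactly one duality. Composing with it, we may assume that $F|_\cG\cong\id$. Then $[Z,X]\cong[FZ,FX]\cong[Z,FX]$ naturally in $Z\in\cK$ and in $X$. By Theorem \ref{dense}, $F\cong\id$.
\end{proof}

We end with the case of connected types without base point, which is the setting of the semistrictification theorem of \cite{pao}.

\begin{corollary}\label{conn}
Let $\cC_0$ be an $\infty$-category with colimits of all small connected diagrams. If $\Ho(\cC_0)$ is equivalent to the homotopy category of connected $m$-types, then $\cC_0$ is equivalent to the $\infty$-category of connected $m$-types. Moreover, every self-equivalence of this homotopy category is isomorphic to the identity.
\end{corollary}

\begin{proof}
Let $\cC$ be the $\infty$-category of set-indexed families of objects of $\cC_0$, that is, its free completion under coproducts. A diagram in $\cC$ determines a diagram in $\cC_0$, indexed by the category of elements of its diagram of index sets. The colimits over the components of that category form a colimit in $\cC$. So $\cC$ is cocomplete.

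The category $\Ho(\cC)$ is the free completion of $\Ho(\cC_0)$ under coproducts, which is the homotopy category of all $m$-types. The first claim follows from Theorem \ref{main}, by restricting to connected objects. For the second, extend a self-equivalence to the completion and apply Corollary \ref{aut}.
\end{proof}

It follows that, up to isomorphism, the classifying space functor is the only equivalence between the localization of Tamsamani's weak $n$-groupoids and the homotopy category of $n$-types. The same holds for the equivalence between semistrict groupoids and connected types obtained in \cite{pao}. These two statements do not require any colimits to exist.

\section{Directions for further work}\label{furth}

We close with three questions which our method does not settle.

\medskip
\textbf{a)} Is the homotopy category of \emph{pointed} connected $m$-types rigid? This is the category naturally described by cat$^n$-groups and by simplicial groups. The space of pointed maps from a connected space to $BQ$ is discrete, so the monodromy used in Section \ref{secmap} is not available.

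\medskip
\textbf{b)} We have assumed that $n$ is finite. One can ask the same question for $(\infty,\infty)$-categories, with either the inductive or the coinductive notion of equivalence. In the coinductive case we do not know which objects should replace the cellular ones.

\medskip
\textbf{c)} The proof of Theorem \ref{push} uses only that $\cD$ is presentable and cartesian closed, together with the facts about connected objects and covering spaces in Section \ref{back}. It is therefore natural to ask which $\infty$-toposes are determined by their homotopy categories. The missing ingredient is an analogue of Theorem \ref{dense}.

\end{document}
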